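\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Non-Hamiltonian actions from torus bundles]
{Non-Hamiltonian actions with isolated fixed points from torus bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using K3 surfaces, Jang and Tolman proved that for every $k \geq 5$ some
closed, connected six-dimensional symplectic manifold carries a
non-Hamiltonian symplectic circle action with exactly $2k$ fixed points.
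We give a short, elementary proof by filling in the ends of a flat
four-torus bundle over a punctured sphere.
The proof works for every $k \geq 1$; in particular, it gives
an action with exactly two fixed points.
\end{abstract}

\maketitle

\section{Introduction}

Consider an action of the circle $S^1 = \R/\Z$ on a closed, connected
symplectic manifold $(M,\omega)$, with generating vector field $\xi$.
We call the action {\bf symplectic} if the one-form $\iota_\xi \omega$ is
closed, and {\bf Hamiltonian} if it is exact.
Near a fixed point of a symplectic action there are complex Darboux
coordinates in which $t \in S^1$ acts by
$z_j \mapsto e^{2\pi i w_j t} z_j$; the integers $w_j$ are the
{\bf weights} at that point.

A Hamiltonian action has fixed points, because a primitive of
$\iota_\xi\omega$ has critical points. Does the converse hold?
It does for K\"ahler actions, by Frankel \cite{Fr}, and in dimension four, by
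McDuff \cite{Mc}. It fails in dimension six, where McDuff found a
non-Hamiltonian action whose fixed set consists of tori.
The case of isolated fixed points, posed in \cite{MS}, stayed open until
Tolman produced a six-dimensional non-Hamiltonian action with $32$ fixed
points \cite{To}.
Jang and Tolman then obtained $2k$ fixed points for every $k \geq 5$
\cite[Theorem 1]{JT}, and asked whether two fixed points are possible.
See \cite{HK} for a recent account of the known examples.

The manifolds in \cite{To} and \cite{JT} are assembled along a circle-valued
moment map whose reduced spaces are smooth or singular K3 surfaces.
The proof in \cite{JT} draws on the period map and K\"ahler--Einstein metrics
for singular K3 surfaces \cite{KT}, on the theory of tame circle actions
\cite{TWa}, and on a uniqueness theorem from \cite{To} that supplies the gluing
maps. The purpose of this paper is to replace all of this by a computation in
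coordinates, which also removes the restriction on $k$.

\begin{Theorem}\label{main}
For every integer $k \geq 1$, some closed, connected six-dimensional
symplectic manifold admits a non-Hamiltonian symplectic circle action with
exactly $2k$ fixed points. The weights are $\{2,-1,-1\}$ at $k$ of these points
and $\{-2,1,1\}$ at the others.
\end{Theorem}

The cases $k \geq 5$ give the main theorem of \cite{JT}, and the case $k=1$
answers the question above. No other positive numbers of fixed points can
occur: a finite fixed set has $\chi(M)$ elements, and the Euler characteristic
of a closed oriented six-manifold is even.

Here is the plan of the proof. Our manifolds map to the two-sphere, and the
general fiber is a symplectic four-torus $F$ on which the circle acts by
translation.

In Section~\ref{free}, we associate a flat $F$-bundle over a punctured sphere
to each relation $g_1 \cdots g_r = \id$ among equivariant symplectomorphisms
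of $F$. The circle acts freely on this bundle. To compactify it, we need a
``cap'' for each monodromy $g_j$.

In Section~\ref{lfree}, we observe that if $g$ generates a finite group acting
freely on $F$, then it has a cap with no fixed points. We also write down a
relation $T f_1 f_2 f_3 = \id$, where $f_1,f_2,f_3$ are of this kind and $T$ is
a certain shear.

In Section~\ref{fixed}, we construct a cap for $T$ with two fixed points.
It is the quotient by a lattice of the toric manifold associated to an
infinite polyhedron with hexagonal faces.

In Section~\ref{proof}, we attach these caps to the bundle given by the
relation $(T f_1 f_2 f_3)^k = \id$. The resulting action is not Hamiltonian
because its restriction to a fiber is not.

Both kinds of caps are symplectic versions of known objects. The first is the
neighborhood of a multiple fiber, as in Kodaira's logarithmic transformation
\cite{Ko}. The second is a Mumford degeneration of abelian surfaces \cite{Mu};
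as a symplectic manifold described by a hexagonal polyhedron, it appears in
Cannizzo's work on mirror symmetry \cite{Ca}, which builds on \cite{AAK}.
We construct it by the methods of Delzant and Lerman \cite{De}, \cite{Le}.
The idea of completing a family of four-tori over a punctured sphere by this
Mumford fiber together with multiple fibers comes from Alp\"oge's construction
of a complex structure on $S^6$ \cite{Al}; see also \cite{Vi}.
What we add is a monodromy relation that respects both the symplectic form of
the toric cap and a circle action, and its application to
Theorem~\ref{main}. The proof below does not depend on any result from these
papers.

\section{Free circle actions}\label{free}

This section describes the flat bundles that form the bulk of our manifolds,
and specifies what is needed to fill in their ends.

Let $F := \R^4/\Z^4$, with coordinates $(x_1,y_1,x_2,y_2)$ and symplectic form
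$$\sigma := 3\, dx_1 \wedge dy_1 + dx_2 \wedge dy_2.$$
Let $t \in S^1$ act on $F$ by adding $t$ to $y_1$, and let $G$ be the group of
$S^1$ equivariant symplectomorphisms of $F$. Given $g \in G$, define
$$N_g := (F \times \R \times \R)\big/\!\sim, \qquad \text{where} \quad
(p,h,\phi) \sim (g(p),h,\phi+1).$$
The symplectic form $\sigma + dh \wedge d\phi$, the circle action on $F$, and
the function $h$ all descend to $N_g$.

\begin{Definition}\label{cap}
A {\bf cap} for $g \in G$ is a six-dimensional symplectic manifold $W$, without
boundary, with a symplectic circle action and a continuous invariant
function $h \colon W \to \R$ such that:
\begin{enumerate}
\item The set $\{h \leq c\} \subset W$ is compact and connected for all $c>0$.
\item There is an equivariant symplectomorphism from $\{h>0\} \subset W$ to
$\{h > 0\} \subset N_g$ that preserves $h$.
\end{enumerate}
\end{Definition}

Fix an area form on $S^2$ and distinct points $q_1,\dots,q_r \in S^2$, where
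$r \geq 2$; let $\Sigma := S^2 \smallsetminus \{q_1,\dots,q_r\}$. For some small
$\epsilon > 0$, choose disjoint open Darboux disks $D_j$ of area $\epsilon$
centered at the $q_j$. If we write the complex Darboux coordinate on $D_j$ as
$\sqrt{h/\pi}\, e^{2\pi i \phi}$, then $0 \leq h < \epsilon$ and the area form
is $dh \wedge d\phi$.

\begin{Proposition}\label{bundle}
Let $g_1,\dots,g_r \in G$ satisfy $g_1 \cdots g_r = \id$. Then there is a
symplectic manifold $E$ with a free symplectic circle action and an invariant
fiber bundle projection $E \to \Sigma$ such that:
\begin{enumerate}
\item Each fiber is equivariantly symplectomorphic to $F$.
\item The preimage of $D_j \smallsetminus \{q_j\}$ is equivariantly
symplectomorphic to $\{0 < h < \epsilon\} \subset N_{g_j}$, by a map that
preserves $h$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\widetilde\Sigma$ be the universal cover of $\Sigma$, with the pulled back
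area form. The standard loops around the punctures give a presentation
$$\Gamma = \langle \gamma_1,\dots,\gamma_r \mid \gamma_1 \cdots \gamma_r = 1
\rangle$$
of the deck group. Here, $\gamma_j$ has infinite order and generates the
stabilizer of one component of the preimage of $D_j \smallsetminus \{q_j\}$.
This component is a strip $(0,\epsilon) \times \R$, on which $\gamma_j$ acts by
$(h,\phi) \mapsto (h,\phi+1)$.

By assumption, $\Gamma$ acts on $F$ through $\gamma_j \mapsto g_j$. Let $E$ be
the quotient of $F \times \widetilde\Sigma$ by the diagonal action of $\Gamma$.
The product symplectic form and the circle action descend to $E$, and (1)
holds. The preimage of $D_j \smallsetminus \{q_j\}$ in $E$ is
$(F \times (0,\epsilon) \times \R)/\langle \gamma_j \rangle$, which proves (2).
\end{proof}

\section{Locally free circle actions}\label{lfree}

Our goal in this section is a relation between the shear
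\begin{equation}\label{shear}
T(x_1,y_1,x_2,y_2) := (x_1,\ y_1 + 2x_1 + x_2,\ x_2,\ y_2 + 3x_1 + 2x_2)
\end{equation}
and elements of $G$ whose caps contribute no fixed points.

\begin{Proposition}\label{relation}
The map $T$ lies in $G$. Moreover, there exist $f_1,f_2,f_3 \in G$ such that
$T f_1 f_2 f_3 = \id$ and each $f_j$ has a cap with no fixed points.
\end{Proposition}

The caps come from the following lemma.

\begin{Lemma}\label{finite}
If $g \in G$ generates a finite group that acts freely on $F$, then $g$ has a
cap with no fixed points.
\end{Lemma}

\begin{proof}
Let $\nu$ be the order of $g$. The map
$(p,z) \mapsto (g(p), e^{2\pi i/\nu} z)$ generates a free symplectic $\Z_\nu$
action on $F \times \C$ that commutes with the circle action on $F$. Let
$W := (F \times \C)/\Z_\nu$ and $h := \pi |z|^2/\nu$. Since the circle acts
freely on the finite cover $F \times \C$, it has no fixed points in $W$.
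Condition (1) of Definition~\ref{cap} is clear. The substitution
$z = \sqrt{\nu h/\pi}\, e^{2\pi i \phi/\nu}$ turns the standard area form on
$\C \smallsetminus \{0\}$ into $dh \wedge d\phi$, and the generator of $\Z_\nu$
into $(p,h,\phi) \mapsto (g(p),h,\phi+1)$. This proves condition (2).
\end{proof}

The relation comes from a calculation with two linear maps of $F$:
\begin{align*}
A(x_1,y_1,x_2,y_2) &:= (x_1,\ y_1 - x_1 - y_2,\ y_2,\ -3x_1 - x_2 - y_2),\\
B(x_1,y_1,x_2,y_2) &:= (x_1,\ y_1 - x_1 + x_2,\ 3x_1 - x_2 + y_2,\ -x_2).
\end{align*}

\begin{Lemma}\label{matrices}
The maps $T$, $A$, and $B$ lie in $G$, and
$$A^3 = B^3 = (TAB)^2 = \id.$$
\end{Lemma}

\begin{proof}
For $p = (x_1,y_1,x_2,y_2)$, substitution gives
\begin{align*}
A^2(p) &= (x_1,\ y_1 + x_1 + x_2,\ -3x_1 - x_2 - y_2,\ x_2),\\
B^2(p) &= (x_1,\ y_1 + x_1 + y_2,\ -y_2,\ -3x_1 + x_2 - y_2),\\
TA(p) &= (x_1,\ y_1 + x_1,\ y_2,\ y_2 - x_2),\\
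TAB(p) &= (x_1,\ y_1 + x_2,\ -x_2,\ -3x_1 - y_2).
\end{align*}
Applying $A$ to the first line, $B$ to the second, or $TAB$ to the last returns
$p$. In particular, $A$, $B$, and $T$ are diffeomorphisms of $F$. They visibly
commute with translation in $y_1$. Finally,
\begin{align*}
T^*\sigma &= 3\,dx_1 \wedge (dy_1 + dx_2) + dx_2 \wedge (dy_2 + 3\,dx_1)
= \sigma,\\
A^*\sigma &= 3\,dx_1 \wedge (dy_1 - dy_2) - dy_2 \wedge (3\,dx_1 + dx_2)
= \sigma,\\
B^*\sigma &= 3\,dx_1 \wedge (dy_1 + dx_2) - (3\,dx_1 + dy_2) \wedge dx_2
= \sigma. \qedhere
\end{align*}
\end{proof}

Linear maps fix the origin, so we add translations to obtain free actions.

\begin{proof}[Proof of Proposition~\ref{relation}]
Let $R \in G$ be the translation that adds $\frac{1}{12}$ to $x_1$, and define
$$f_1 := RA, \qquad f_2 := RB, \qquad f_3 := (T f_1 f_2)^{-1}.$$
Then $T f_1 f_2 f_3 = \id$. Each $f_j$ is an affine map with translation part
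in $\Q^4/\Z^4$, and the linear parts are $A$, $B$, and $(TAB)^{-1}$. By
Lemma~\ref{matrices}, $f_j^6$ is therefore a rational translation, and so $f_j$
has finite order.

Since $T$, $A$, and $B$ preserve $x_1$, the maps $f_1$, $f_2$, and $f_3$ add
$\frac{1}{12}$, $\frac{1}{12}$, and $-\frac16$ to $x_1 \in \R/\Z$,
respectively. Hence, if $f_j^n$ fixes a point of $F$, then $6$ divides $n$. But
then $f_j^n$ is a translation that fixes a point, so it is the identity. Thus
the group generated by $f_j$ acts freely, and Lemma~\ref{finite} applies.
\end{proof}

\begin{Remark}
Lemma~\ref{matrices} is the step that has no analog when the fiber is a
two-torus. There, the equivariant linear symplectomorphisms form an infinite
cyclic group, and so a nontrivial shear is not a product of such maps of finite
order. This is consistent with McDuff's theorem in dimension four.
\end{Remark}

\section{Circle actions with fixed points}\label{fixed}

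We now turn to the pieces that contain the fixed points.

\begin{Proposition}\label{toriccap}
The shear $T$ has a cap with exactly two fixed points; their weights are
$\{2,-1,-1\}$ and $\{-2,1,1\}$.
\end{Proposition}

We begin by putting action-angle coordinates on a cover of $N_T$. Let $V$ be a
Euclidean plane with a basis $a,b$ such that $|a|^2 = |b|^2 = 2$ and
$\langle a,b \rangle = 1$, and let $\Lambda := \Z a + \Z b$. Define a
three-torus
$$K := (V/\Lambda) \times (\R/\Z).$$
Given $V$-valued functions $x$ and $y$, we write
$\langle dx \wedge dy \rangle$ for the two-form
$\sum_{j} d\langle x,v_j \rangle \wedge d\langle y,v_j \rangle$, where
$v_1,v_2$ is any orthonormal basis of $V$.

\begin{Lemma}\label{coordinates}
Let $m \in \Lambda$ act on $V \times \R \times K$ by
\begin{equation}\label{deck}
m \cdot (x,h,\theta,\phi) := (x + m,\ h,\ \theta - \phi m,\ \phi).
\end{equation}
There is an identification $N_T = (V \times \R \times K)/\Lambda$, preserving
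$h$, under which $t \in S^1$ acts by adding $t(a+b)$ to $\theta$ and the
symplectic form is
\begin{equation}\label{form}
\langle dx \wedge d\theta \rangle + ds \wedge d\phi,
\qquad \text{where } s := h + \tfrac12 |x|^2.
\end{equation}
\end{Lemma}

\begin{proof}
Both $(2a-b,\ a-b)$ and $(a+b,\ -b)$ are bases of $\Lambda$, so we can
identify $F$ with $(V/\Lambda)^2$ by setting
$$x := x_1(2a-b) + x_2(a-b) \quad \text{and} \quad y := y_1(a+b) - y_2 b.$$
The matrix of inner products between these bases is
$\operatorname{diag}(3,1)$; hence, $\sigma = \langle dx \wedge dy \rangle$.
Since $x = (2x_1 + x_2)(a+b) - (3x_1 + 2x_2)b$, formula \eqref{shear} becomes
$T(x,y) = (x,y+x)$. The circle acts by adding $t(a+b)$ to $y$.

Thus, $N_T$ is the quotient of $\{(x,y,h,\phi)\} = V \times V \times \R^2$ by
the group generated by the maps
$$y \mapsto y + m, \qquad (y,\phi) \mapsto (y+x,\phi+1), \qquad
x \mapsto x + m,$$
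where $m \in \Lambda$ and the coordinates not shown are unchanged. Replace $y$
by the coordinate $\theta := y - \phi x$. These maps become
$\theta \mapsto \theta + m$, $\phi \mapsto \phi + 1$, and \eqref{deck},
respectively. Finally, since $\langle dx \wedge dx \rangle = 0$,
$$\langle dx \wedge dy \rangle + dh \wedge d\phi
= \langle dx \wedge d\theta \rangle
+ \big(\langle x, dx \rangle + dh\big) \wedge d\phi,$$
which is \eqref{form}.
\end{proof}

Next, we cut $V \times \R \times K$ along a $\Lambda$ invariant polyhedron. For
$n \in \Lambda$, define $e_n := (-n,1) \in \Lambda \times \Z$ and
\begin{equation}\label{ell}
\ell_n(x,h) := h + \tfrac12 |x-n|^2
= s - \langle n, x \rangle + \tfrac12 |n|^2.
\end{equation}
Let
$$P := \{ \ell_n \geq 0 \text{ for all } n \in \Lambda \}
= \big\{ (x,h) \in V \times \R \ \big|\
h \geq -\tfrac12 \dist(x,\Lambda)^2 \big\}.$$
In the coordinates $(x,s)$, this is a convex polyhedron. Given $p \in P$, let
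$K_p \subset K$ be the subtorus whose Lie algebra is spanned by those $e_n$ for
which $\ell_n(p) = 0$. Define a topological space
$$Y := (P \times K)\big/\!\sim, \qquad \text{where }
(p,\kappa) \sim (p,\kappa') \text{ if } \kappa - \kappa' \in K_p.$$

To describe charts on $Y$, call a set of three points of $\Lambda$ at mutual
distance $\sqrt2$ a {\bf triangle}. Every triangle $\tau$ is a translate of
exactly one of $\{0,a,b\}$ and $\{0,-a,-b\}$. Hence, $\{e_n\}_{n \in \tau}$ is
a basis of $\Lambda \times \Z$, and the equation
$$(\theta,\phi) = \sum_{n \in \tau} \alpha^\tau_n\, e_n$$
defines coordinates $\alpha^\tau_n \in \R/\Z$ on $K$. Let $P_\tau \subset P$ be
the set where $\ell_n > 0$ for all $n \notin \tau$, and let $Y_\tau \subset Y$
be its preimage. Define $z^\tau \colon Y_\tau \to \C^3$ by
$$z^\tau_n := \sqrt{\ell_n/\pi}\; e^{2\pi i \alpha^\tau_n}
\qquad \text{for } n \in \tau.$$

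\begin{Lemma}\label{charts}
The maps $z^\tau$ form an atlas of Darboux charts for a symplectic manifold
structure on $Y$, and the image of each chart contains the origin. On the open
set where every $\ell_n$ is positive, this structure agrees with the one on
$V \times \R \times K$ given by \eqref{form}.
\end{Lemma}

\begin{proof}
On any bounded subset of $V \times \R$, all but finitely many $\ell_n$ are
positive; hence, $P_\tau$ is open in $P$. If $\ell_n$ vanishes at
$(x,h) \in P$, then $n$ is a nearest lattice point to $x$. The Voronoi cells of
$\Lambda$ are regular hexagons, which meet in threes at the centers of the
triangles. So the lattice points nearest to $x$ lie in a single triangle, and
the sets $P_\tau$ cover $P$.

By \eqref{ell}, the three functions $\{\ell_n\}_{n \in \tau}$ are affine
coordinates on $(x,s)$-space. They identify $P_\tau$ with an open subset of
$[0,\infty)^3$. This subset contains $0$, which corresponds to the point where
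$x$ is the center of $\tau$ and $h = -\frac13$. Polar coordinates give a
quotient map $[0,\infty)^3 \times (\R/\Z)^3 \to \C^3$, and over $P_\tau$ it
makes exactly the identifications that define $Y$. Therefore, $z^\tau$ is a
homeomorphism onto an open neighborhood of the origin. It follows that $Y$ is
second countable. It is also Hausdorff, because two points either have
different images in $P$ or lie in a common chart.

Now let $\tau$ and $\tau'$ be triangles. For $m \in \tau$, write
$e_m = \sum_{n \in \tau'} c_{nm} e_n$ with $c_{nm} \in \Z$. Then
$\alpha^{\tau'}_n = \sum_{m \in \tau} c_{nm} \alpha^\tau_m$, and
$c_{nm} = \delta_{nm}$ whenever $m \in \tau \cap \tau'$. On
$Y_\tau \cap Y_{\tau'}$, we have $\ell_n > 0$ for all
$n \notin \tau \cap \tau'$, and
$$z^{\tau'}_n =
\prod_{m \in \tau \smallsetminus \tau'}
\left( \frac{z^\tau_m}{|z^\tau_m|} \right)^{c_{nm}} \cdot\
\begin{cases}
z^\tau_n & \text{if } n \in \tau' \cap \tau,\\
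\sqrt{\ell_n/\pi} & \text{if } n \in \tau' \smallsetminus \tau.
\end{cases}$$
The coordinates $z^\tau_m$ that occur in the product do not vanish. In the
second case, $\ell_n$ is positive and is an affine function of the three
numbers $|z^\tau_m|^2$. Hence, the transition maps are smooth.

Finally, on the dense open set where every $\ell_n$ is positive, nothing is
identified and $z^\tau$ is a diffeomorphism onto its image for the usual
smooth structure. Since $\theta = -\sum_n \alpha^\tau_n n$ and
$\phi = \sum_n \alpha^\tau_n$, it pulls back the standard form on $\C^3$ to
$$\sum_{n \in \tau} d\ell_n \wedge d\alpha^\tau_n
= \sum_{n \in \tau} \big(ds - \langle n, dx \rangle\big) \wedge d\alpha^\tau_n
= ds \wedge d\phi + \langle dx \wedge d\theta \rangle.$$
This is \eqref{form}, which does not depend on $\tau$. By continuity, the
transition maps are symplectic everywhere.
\end{proof}

It remains to divide by the lattice and count the fixed points.

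\begin{proof}[Proof of Proposition~\ref{toriccap}]
Fix $m \in \Lambda$. We have $\ell_{n+m}(x+m,h) = \ell_n(x,h)$, and the
automorphism $(\theta,\phi) \mapsto (\theta - \phi m,\phi)$ of $K$ takes $e_n$
to $e_{n+m}$. So \eqref{deck} induces an action of $\Lambda$ on $Y$, in which
$m$ maps $Y_\tau$ to $Y_{\tau+m}$ and pulls back $z^{\tau+m}_{n+m}$ to
$z^\tau_n$. In particular, this action is smooth and symplectic. It is free and
proper because it covers the translation action of $\Lambda$ on $V$. Therefore,
$W := Y/\Lambda$ is a symplectic manifold, and $h$ descends to a continuous
function on $W$.

Let $t \in S^1$ act on $Y$ by adding $t(a+b)$ to $\theta$. This action commutes
with $\Lambda$ and preserves $h$ and each $Y_\tau$. Since
$$(a+b,0) = 2e_0 - e_a - e_b = -2e_0 + e_{-a} + e_{-b},$$
it is linear in the chart $z^\tau$, with weights $\{2,-1,-1\}$ if $\tau$ is a
translate of $\{0,a,b\}$ and weights $\{-2,1,1\}$ if $\tau$ is a translate of
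$\{0,-a,-b\}$. Hence, it is smooth and symplectic, and its fixed points are the
origins of the charts, one over the center of each triangle. Since $S^1$ is
connected and $Y \to W$ is a covering, the fixed points of $W$ are the images
of those of $Y$. There are two $\Lambda$ orbits of triangles, so $W$ has
exactly two fixed points, with the stated weights.

Given $c > 0$ and a closed fundamental parallelogram $\Pi \subset V$ for
$\Lambda$, the set $\{h \leq c\} \subset W$ is the image of the compact,
connected set
$$\big\{ (x,h) \ \big|\ x \in \Pi \text{ and }
-\tfrac12 \dist(x,\Lambda)^2 \leq h \leq c \big\} \times K.$$
Moreover, every $\ell_n$ is positive when $h > 0$. So by Lemmas~\ref{charts}
and~\ref{coordinates}, the set $\{h>0\} \subset W$, with its symplectic form,
circle action, and function $h$, is
$$\big(V \times (0,\infty) \times K\big)/\Lambda = \{h > 0\} \subset N_T.$$
Thus, $W$ is a cap for $T$.
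\end{proof}

\section{Constructing the examples in Theorem~\ref{main}}\label{proof}

To finish, we attach the caps from the last two sections to a bundle from
Section~\ref{free}.

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $k \geq 1$ and let $r := 4k$. Let $g_1,\dots,g_r$ be the sequence
$T,f_1,f_2,f_3$ from Proposition~\ref{relation}, repeated $k$ times. Then
$g_1 \cdots g_r = \id$; let $E \to \Sigma$ be the bundle given by
Proposition~\ref{bundle}. For each $j$, let $W_j$ be the cap for $g_j$ given by
Proposition~\ref{toriccap} or Proposition~\ref{relation}, and let
$U_j := \{h < \epsilon\} \subset W_j$.

Both $\{h > 0\} \subset U_j$ and the part of $E$ over
$D_j \smallsetminus \{q_j\}$ are identified with
$\{0 < h < \epsilon\} \subset N_{g_j}$. Use these identifications to glue
$U_1,\dots,U_r$ to $E$, and call the resulting space $M$.

The function $h$ on $U_j$ extends to a continuous function $h_j$ on $M$ that
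equals $\epsilon$ outside $U_j$. If two points of $M$ do not lie together in
one of the open sets $E,U_1,\dots,U_r$, then for some $j$ one of them has
$h_j \leq 0$ and the other has $h_j = \epsilon$. Hence, $M$ is Hausdorff. Since
the gluing maps are equivariant symplectomorphisms, $M$ is a six-dimensional
manifold with a symplectic form $\omega$ and a symplectic circle action.

The manifold $M$ is compact, because it is the union of the compact sets
$\{h \leq \epsilon/2\} \subset U_j$ and the part of $E$ over a compact subset
of $\Sigma$. It is connected, because $E$ and each $U_j$ are connected and each
$U_j$ meets $E$.

There are no fixed points in $E$ or in the caps for $f_1$, $f_2$, and $f_3$.
Each of the $k$ caps for $T$ has two fixed points, with weights $\{2,-1,-1\}$
and $\{-2,1,1\}$; these lie in $\{h \leq 0\} \subset U_j$. So $M$ has exactly
$2k$ fixed points, with the required weights.

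Finally, the restriction of $\iota_\xi \omega$ to a fiber $F \subset E$ is
$-3\,dx_1$, which is not exact. Therefore, the action is not Hamiltonian.
\end{proof}

\end{document}
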